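\documentclass[10pt,journal,compsoc]{IEEEtran}
\usepackage{amsmath,amssymb}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathsf{E}}
\newcommand{\var}{\mathop{\sf Var}}
\newcommand{\ADS}{\mathop{\rm ADS}\nolimits}
\newcommand{\piv}{\mathop{\rm piv}\nolimits}
\newcommand{\tO}{\tilde{O}}

\begin{document}

\title{All-Distances Sketches Beyond Decay:\\
Tight Bounds for Every Distance Kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\IEEEcompsoctitleabstractindextext{
\begin{abstract}
Many measures of the position of a node $v$ in a graph are sums
$\sum_u \alpha(d_{vu})$ of a kernel $\alpha$ over distances to a set
of targets. When the kernel decays, all-distances sketches (ADS)
estimate these sums for all nodes, with small relative error, in
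near-linear time. For other kernels, guarantees were known only in
special cases, such as the sum of distances.

We show that the cost of the problem is governed, for every kernel, by
one number $\Lambda$. In directed graphs, $\Lambda$ is the largest
factor by which $\alpha$ grows between two distances. In undirected
graphs, it is the largest factor by which $\alpha$ grows while the
distance at most \emph{triples}. We introduce annular sketches, and
obtain unbiased estimates with relative error $\epsilon$ in
$\tO(m\Lambda/\epsilon^2)$ time and $\tO(n\Lambda/\epsilon^2)$ memory.

We prove matching lower bounds for each individual kernel. For
$\Lambda\ge2$, every streaming algorithm with a constant number of
passes needs $\Omega(n\min\{n,\Lambda/\epsilon^2\})$ bits. Under
standard fine-grained hypotheses, time $m\Lambda^{1-o(1)}$ is
necessary for polynomially large $\Lambda$, up to $m$ in directed
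graphs and up to $\sqrt m$ in undirected graphs. In particular, we
obtain a zero-one law for the kernels that can be estimated in almost
linear time.
\end{abstract}
}

\maketitle

\section{Introduction}
Shortest-path distances are the basis of many measures of centrality,
influence, and accessibility in large networks. Given a \emph{kernel}
$\alpha:(0,\infty)\to[0,\infty)$ and a set $T$ of \emph{target} nodes,
such a measure has the form
\begin{equation}\label{C:eq}
C_\alpha(v)=\sum_{u\in T \,\mid\, 0<d_{vu}<\infty}\alpha(d_{vu})\ ,
\end{equation}
where $d_{vu}$ is the distance from $v$ to $u$. The set $T$ selects
nodes by their meta-data. More generally, each target can have a
kernel of its own:
\begin{equation}\label{Q:eq}
Q_g(v)=\sum_{u \,\mid\, 0<d_{vu}<\infty} g(u,d_{vu})\ .
\end{equation}
In a graph with $n$ nodes and $m$ edges, computing these values for
all nodes takes $n$ shortest-path searches. We would like to spend
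time close to $m$ and to obtain, for each node, an estimate with small
\emph{relative} error.

This is possible when $\alpha$ is non-increasing, which covers
neighborhood sizes, harmonic centrality, and exponential decay. The
tool is the \emph{all-distances sketch} (ADS)
\cite{Cohen97,CK07decay,CK07bottomk}, which also underlies the systems
ANF and HyperANF \cite{ANF,HyperANF}. Cohen's Historic Inverse
Probability (HIP) estimators \cite{HIP} apply to a sketch with
parameter $k$ and have a coefficient of variation (CV) of
$O(1/\sqrt k)$ for all these kernels.

HIP is unbiased for every statistic \eqref{Q:eq}, but its relative
error is unbounded once the kernel is allowed to grow. The sum of
distances, $\alpha(d)=d$, therefore needed separate techniques
\cite{EW01,CDPW14}. For undirected graphs it was settled by Chechik,
Cohen, and Kaplan \cite{CCK15}, who draw one global weighted sample. A
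global sample does not help with local versions of this sum, such as
the sum of distances to the targets within radius $r$, or with kernels
such as $d^2e^{-d}$ that rise and then fall. At the other extreme,
counting the targets at distance exactly $r$ is as hard as the
Orthogonal Vectors problem, by the constructions in \cite{RV13,AVW16}.
To our knowledge, the boundary between the easy and the hard kernels
was not known.

We locate this boundary and determine the cost on both sides of it.
For $\kappa>1$, the \emph{growth} $\Lambda_\kappa(\alpha)$ is the
smallest $\Lambda\ge1$ such that
\begin{equation}\label{growth:eq}
\alpha(y)\le\Lambda\,\alpha(x)\quad\text{whenever } 0<x\le y\le\kappa x\ .
\end{equation}
It is $\infty$ if there is no such $\Lambda$, and $\Lambda_\infty$ is
defined with no upper limit on $y$. The parameter that matters is
\[
\Lambda=\begin{cases}
\Lambda_3(\alpha) & \text{in undirected graphs,}\\
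\Lambda_\infty(\alpha) & \text{in directed graphs.}
\end{cases}
\]
No smoothness is required, and the kernel may drop arbitrarily fast.
Table~\ref{ex:tab} lists examples. We now describe our results and the
organization of the paper.

\begin{table}[t]
\centering
\caption{Growth of some kernels ($p>0$).\label{ex:tab}}
\begin{tabular}{lcc}
\hline
$\alpha(d)$ & undirected & directed\\
\hline
non-increasing & $1$ & $1$\\
$d^p$ & $3^p$ & $\infty$\\
$d^p$ for $d<r$, and $0$ beyond & $3^p$ & $\infty$\\
$d^pe^{-d}$ & $3^p$ & $\infty$\\
$1$ for $r\le d<2r$, and $0$ elsewhere & $\infty$ & $\infty$\\
\hline
\end{tabular}
\end{table}

\smallskip\noindent
{\bf Annular sketches:}
In an ADS, a target competes for inclusion with all the closer
targets. When the kernel grows, most of these competitors may
contribute almost nothing to the sum. In Section~\ref{annular:sec} we
construct a sketch of an undirected graph in which a target at
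distance $y$ effectively competes only with the targets at distances
from about $y/3$ to $y$. The sketches of all nodes are computed in
$\tO(km)$ time.

The construction assigns each node to the lowest-ranked target in a
ball around it. This is the clustering rule of Calinescu, Karloff, and
Rabani \cite{CKR}, and its sensitivity to local volume growth was
exploited in \cite{FRT,MN07}. We use it to hide the inner ball of
every node at once, and we pay for a failure with the volume of the
surrounding annulus. A padded decomposition used as a black box would
give an inner radius of only $y/\log n$. Sampling separately at each
distance scale was used for smooth kernels in Euclidean space in
\cite{BCIS18}.

\smallskip\noindent
{\bf Estimators for every kernel:}
In Section~\ref{est:sec} we apply HIP to these sketches and obtain
unbiased estimates with
\[
\text{CV}\le 2\sqrt{\Lambda/(k-1)}\ .
\]
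Relative error $\epsilon$ thus costs $\tO(m\Lambda/\epsilon^2)$ time
and $\tO(n\Lambda/\epsilon^2)$ memory. Up to logarithmic factors, this
contains the guarantees of \cite{HIP} and \cite{CCK15} for these sums.
If the constant $3$ is replaced by $3+\delta$, one set of sketches
serves all kernels, and the kernel can be chosen afterwards.

\smallskip\noindent
{\bf Lower bound on memory:}
In Section~\ref{mem:sec} we show that for \emph{every} kernel with
$\Lambda\ge2$, an algorithm that makes $p$ passes over the edges needs
$\Omega(n\min\{n,\Lambda/\epsilon^2\}/p)$ bits. The bound is
unconditional, and it holds on graphs on which our algorithm makes
four passes. Hence the constant $3$, the linear dependence on
$\Lambda$, and its product with $1/\epsilon^2$ are all inherent.

\smallskip\noindent
{\bf Lower bounds on time:}
In Section~\ref{time:sec} we consider kernels with $\Lambda=m^\gamma$.
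We show that the optimal exponent of the running time is $1+\gamma$.
For directed graphs this holds for $\gamma\le1$, under the Strong
Exponential Time Hypothesis (SETH). For undirected graphs it holds for
$\gamma\le1/2$, under the $k$-Cycle Hypothesis. SETH alone gives a
zero-one law for both classes of graphs: almost linear time is
possible when $\Lambda=m^{o(1)}$ and impossible when
$\Lambda=m^{\Omega(1)}$. This is a counterpart, for distance
statistics, of the zero-one laws for frequency statistics of streams
\cite{BO10,BCWY16}.

Finally, in Section~\ref{ext:sec} we extend the estimators to the
general form \eqref{Q:eq}, which includes node weights.

\section{All-distances sketches}\label{ads:sec}
Edge lengths are positive and there are no isolated nodes. In
undirected graphs we assume that the ratio of the largest to the
smallest length is $n^{O(1)}$. The notation $\tO$ hides factors
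polylogarithmic in $n$. The \emph{hop diameter} $D$ is the smallest
number such that every finite distance is attained by a path with at
most $D$ edges.

An algorithm \emph{$\epsilon$-estimates} $C_\alpha$ if, given the
graph and $T$, it outputs for each node $v$ a value that is within
$(1\pm\epsilon)C_\alpha(v)$ with probability at least $2/3$. The
medians of $O(\log n)$ runs are then correct for all nodes with high
probability.

We use sketches of several subsets of the nodes, which we call
\emph{universes}. Fix a universe $U$ and an integer $k\ge2$, and give
the nodes of $U$ independent ranks $r(u)$, uniform in $[0,1]$. A node
$v$ orders the nodes of $U$ that it reaches by distance, breaking ties
by ID. Let $\Phi^U_{vu}$ be the set of \emph{predecessors} of $u$ in
this order. Let $\tau^U_{vu}$ be the $k$th smallest rank in
$\Phi^U_{vu}$, or $1$ if there are fewer than $k$ predecessors. The
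bottom-$k$ sketch is
\[
\ADS_U(v)=\{(u,d_{vu}) \mid r(u)<\tau^U_{vu}\}\ .
\]
The HIP \emph{adjusted weight} $a^U_{vu}$ is $1/\tau^U_{vu}$ if $u$ is
in the sketch, and $0$ otherwise. It can be computed from the sketch,
which contains the $k$ lowest-ranked predecessors of every node.

\begin{lemma}\cite{HIP}\label{hip:lem}
We have $\E[a^U_{vu}]=1$ and
$\var[a^U_{vu}]\le|\Phi^U_{vu}|/(k-1)$. For $u\ne u'$, the weights
$a^U_{vu}$ and $a^U_{vu'}$ are uncorrelated.
\end{lemma}
\begin{IEEEproof}
Given all ranks except $r(u)$, the weight is $1/\tau$ with probability
$\tau=\tau^U_{vu}$, so it has mean $1$ and variance $1/\tau-1$. With
$q\ge k$ predecessors, $\tau$ has the Beta$(k,q-k+1)$ distribution and
$\E[1/\tau]=q/(k-1)$. With fewer predecessors the variance is $0$. If
$u$ precedes $u'$, then $a^U_{vu}$ does not depend on $r(u')$, while
$a^U_{vu'}$ has mean $1$ given all the other ranks.
\end{IEEEproof}

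\begin{lemma}\cite{Cohen97,CK07bottomk,HIP,FL18}\label{comp:lem}
Each sketch has $O(k\log n)$ entries with high probability. The
sketches of all nodes can be computed in $\tO(km)$ expected time, or
in $D$ passes over the edges with $\tO(kn)$ words of memory. The same
holds for $k=1$, and when the nodes are ordered by $d_{vu}+o_u$ for
arbitrary fixed offsets $o_u$.
\end{lemma}
\begin{IEEEproof}
We recall the argument. The $i$th node in the order is included with
probability $\min\{1,k/i\}$, independently of the others, which gives
the size bound. Let $w$ follow $v$ on a shortest path to $u$. Every
predecessor of $u$ at $w$ is also a predecessor at $v$, with or
without offsets. So $u$ can be in the sketch of $v$ only if it is in
the sketch of $w$. We may therefore run a backward Dijkstra search
from each node of $U$, by increasing rank, and prune it wherever the
node is not inserted. Each insertion scans the edges entering one
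node.

In a stream, each node keeps its list from the previous pass and a
current list. An edge $(v,w)$ merges the old list of $w$, shifted by
the edge length, into the current list of $v$. Entries with $k$
lower-ranked predecessors are discarded. By the same containment, the
current list is always the sketch of $v$ with respect to the shortest
walks examined so far. These walks do not depend on the ranks, so the
size bound holds throughout. After $D$ passes the distances are exact.
\end{IEEEproof}

\section{Annular sketches}\label{annular:sec}
In this section the graph is undirected. The sketch is specified by
$k$ and by a finite set $S$ of positive \emph{scales}, the smallest of
which is at most the shortest edge length. For a distance $y$, let
$s(y)$ be the largest scale that is at most $y$.

We first draw a random permutation $r_0$ of $T$. For a node $x$ and a
radius $\rho$, the \emph{pivot} $\piv_\rho(x)$ is the first node under
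$r_0$ in the open ball $\{w\in T\mid d_{xw}<\rho\}$. It is undefined
when the ball is empty. The pivots of $x$ for all radii, and their
distances from $x$, can be read from a bottom-$1$ ADS.

The \emph{label} of a target $u$ at scale $s$ is
\[
\ell_s(u)=\piv_{2s/3}(u)\ .
\]
A node $v$ is \emph{anchored} at scale $s$ if $c=\piv_s(v)$ is defined
and $d_{vc}<s/3$. We then call $c$ its \emph{anchor}. Let
\begin{align*}
K_s(v)&=\{w\in T\mid d_{vw}<s/3\}\ ,\\
R_s(v)&=\{w\in T\mid s/3\le d_{vw}<s\}
\end{align*}
be the \emph{core} and the \emph{ring} of $v$. The labels separate the
core of an anchored node from everything beyond its ring.

\begin{lemma}\label{sep:lem}
Let $v$ have anchor $c$ at scale $s$. Then $\ell_s(w)=c$ for all
$w\in K_s(v)$, and $\ell_s(u)\ne c$ for all $u\in T$ with
$d_{vu}\ge s$.
\end{lemma}
\begin{IEEEproof}
Let $w\in K_s(v)$. The open ball of radius $2s/3$ around $w$ contains
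$c$, since $d_{wc}\le d_{wv}+d_{vc}<2s/3$. It is contained in the open
ball of radius $s$ around $v$, in which $c$ comes first. So
$\ell_s(w)=c$. If $\ell_s(u)=c$, then $d_{vu}\le d_{vc}+d_{cu}<s$.
\end{IEEEproof}

A node may well fail to be anchored, but this is unlikely precisely
when its core is large compared with its ring.

\begin{lemma}\label{fail:lem}
For every node $v$ and scale $s$,
\[
|K_s(v)|\cdot\Pr[v\text{ is not anchored at }s]\le|R_s(v)|\ .
\]
\end{lemma}
\begin{IEEEproof}
We may assume that the core is not empty. Then $\piv_s(v)$ is uniform
in $K_s(v)\cup R_s(v)$, so the probability is
$|R_s(v)|/(|K_s(v)|+|R_s(v)|)$.
\end{IEEEproof}

Different nodes need different labels to be hidden, and we cannot
afford one universe per label. We use the standard device of splitting
by bits. Write node IDs with $b=\lceil\log_2 n\rceil$ bits, and for
$s\in S$, $j\in[b]$, and $\sigma\in\{0,1\}$ define
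\[
U_{s,j,\sigma}=\{u\in T\mid \text{bit $j$ of $\ell_s(u)$ is }\sigma\}\ .
\]
The \emph{annular sketch} of $v$ consists of its pivots, of
$\ADS_T(v)$, and of $\ADS_U(v)$ for the $2b|S|$ universes
$U=U_{s,j,\sigma}$. Each universe has its own ranks, independent of
$r_0$ and of the other ranks. An entry of a universe of scale $s$
also stores the label $\ell_s(u)$. By Lemma~\ref{comp:lem}, all the
annular sketches are computed in $\tO(km|S|)$ expected time, or in
$2D$ passes with $\tO(kn|S|)$ words.

\section{The annular HIP estimator}\label{est:sec}
Fix $v$ and a target $u$ with $0<d_{vu}<\infty$, and let
$s=s(d_{vu})$. We make one universe $U(v,u)$ responsible for $u$. If
$v$ is not anchored at $s$, then $U(v,u)=T$. Otherwise, let $c$ be the
anchor. By Lemma~\ref{sep:lem}, there is a first bit $j$ in which
$\ell_s(u)$ differs from $c$. We take $U(v,u)=U_{s,j,\sigma}$, where
$\sigma$ is bit $j$ of $\ell_s(u)$. This universe contains $u$ and, by
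the same lemma, is disjoint from $K_s(v)$. The estimate is
\begin{equation}\label{est:eq}
\hat C_\alpha(v)=\sum_{u} a^{U(v,u)}_{vu}\,\alpha(d_{vu})\ .
\end{equation}
Algorithm~\ref{est:alg} computes it by one scan of the sketch of $v$.

\begin{algorithm}[t]
\caption{Annular HIP estimate of $C_\alpha(v)$\label{est:alg}}
\DontPrintSemicolon
$\hat C\gets0$\;
\ForEach{universe $U$ and entry $(u,y)\in\ADS_U(v)$ with $y>0$}{
 $s\gets s(y)$\;
 \eIf{$v$ has an anchor $c$ at scale $s$}{
  \If{$U=U_{s,j,\sigma}$, where $j$ is the first bit in which
      $\ell_s(u)$ and $c$ differ}{$\hat C\gets\hat C+\alpha(y)/\tau^U_{vu}$}
 }{
  \If{$U=T$}{$\hat C\gets\hat C+\alpha(y)/\tau^U_{vu}$}
 }
}
\Return $\hat C$
\end{algorithm}

\subsection{Variance}
Let
\[
A_v(y)=|\{w\in T\mid s(y)/3\le d_{vw}\le y\}|\ .
\]
In the HIP variance bound, the term of $u$ is multiplied by the number
of all closer targets. Here it is multiplied only by the size of this
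annulus.

\begin{theorem}\label{var:thm}
For every kernel, the estimate \eqref{est:eq} is unbiased and
\[
\var[\hat C_\alpha(v)]\le\frac{2}{k-1}\sum_u\alpha(d_{vu})^2A_v(d_{vu})\ .
\]
\end{theorem}
\begin{IEEEproof}
Condition on $r_0$, which determines the universes and the choices
$U(v,u)$. By Lemma~\ref{hip:lem} each weight in \eqref{est:eq} has
mean $1$. The weights are pairwise uncorrelated, by the same lemma
within a universe and by independence across universes. The
conditional mean is $C_\alpha(v)$ for every $r_0$, so
\[
\var[\hat C_\alpha(v)]\le\frac1{k-1}\sum_u\alpha(d_{vu})^2\,
\E\big|\Phi^{U(v,u)}_{vu}\big|\ .
\]
Fix $u$, and let $y=d_{vu}$ and $s=s(y)$. A predecessor of $u$ is
either counted by $A_v(y)$ or lies in $K_s(v)$. The latter is possible
only if $v$ is not anchored at $s$. By Lemma~\ref{fail:lem}, the
expected number of predecessors is at most $A_v(y)+|R_s(v)|$. This is
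at most $2A_v(y)$, because $s\le y$.
\end{IEEEproof}

\begin{example}
Let $v$ be the center of a star with $M>9$ edges of length $1$ and one
edge of length $M$, which leads to $u$. Take $T=V$ and $\alpha(d)=d$,
so that $u$ contributes half of $C_\alpha(v)=2M$. In $\ADS_T(v)$ the
node $u$ has $M+1$ predecessors, and for $M\gg k$ the CV of HIP is of
order $\sqrt{M/k}$. With powers of $3$ as scales, the ring of $v$ at
scale $s(M)$ is empty and $v$ is always anchored. The node $u$ has no
predecessors in $U(v,u)$, so its contribution is computed exactly.
\end{example}

\subsection{Choosing the scales}
We say that $S$ is \emph{$\lambda$-adapted} to $\alpha$ if
$\alpha(y)\le\lambda\alpha(z)$ for every distance $y>0$ in the graph
and every $z\in[s(y)/3,y]$. In that case
$\alpha(y)A_v(y)\le\lambda C_\alpha(v)$, and Theorem~\ref{var:thm}
gives
\begin{equation}\label{adapt:eq}
\var[\hat C_\alpha(v)]\le\frac{2\lambda}{k-1}\,C_\alpha(v)^2\ .
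\end{equation}
A geometric sequence of scales with ratio $1+\delta/3$ is
$\Lambda_{3+\delta}(\alpha)$-adapted to every kernel $\alpha$.

\begin{corollary}\label{univ:cor}
For $0<\delta\le1$, there are annular sketches with
$O(\delta^{-1}\log n)$ scales, computed without knowledge of the
kernel, for which every kernel $\alpha$ has CV at most
$\sqrt{2\Lambda_{3+\delta}(\alpha)/(k-1)}$.
\end{corollary}

For $d^p\varphi(d)$, with $p\ge1$ and any non-increasing $\varphi$,
the choice $\delta=1/p$ loses only a constant factor compared with
$3^p$. For kernels with jumps, $\Lambda_{3+\delta}$ can be as large as
$\Lambda_3^2$, and we remove the slack by fitting the scales to the
kernel. A \emph{step kernel} is constant on each of finitely many
intervals of the form $[x,x')$, the first of which starts just above
$0$. It is given as a table, which we assume has at most $m$ entries.

\begin{lemma}\label{scales:lem}
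Let $\alpha$ be a step kernel with $\Lambda=\Lambda_3(\alpha)<\infty$.
There is a $2\Lambda$-adapted set of $O(\log n\cdot\log(2\Lambda))$
scales, which can be found by scanning the table.
\end{lemma}
\begin{IEEEproof}
Cover the range of possible distances by $O(\log n)$ consecutive
intervals $[r,3r)$, and treat each separately. Let $\mu(s)$ be the
minimum of $\alpha$ on $[s/3,s]$. By \eqref{growth:eq},
$\alpha(s)\le\Lambda\mu(s)$. The first scale is $r$. After a scale
$s$, the next one is the smallest $s'\in(s,3r)$ with
$\alpha(s')>2\Lambda\mu(s)$, if there is one.

Let $y\in[r,3r)$ and $s=s(y)$. For $z\in[s/3,s]$, the construction
gives $\alpha(y)\le2\Lambda\mu(s)\le2\Lambda\alpha(z)$. For
$z\in[s,y]$ we have $y\le3z$, so $\alpha(y)\le\Lambda\alpha(z)$. Hence
the scales are $2\Lambda$-adapted.

If $\mu(r)=0$, then $\alpha$ vanishes on $[r,3r)$ and no further scale
is added. Otherwise, consecutive scales satisfy
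$\mu(s')\ge\alpha(s')/\Lambda>2\mu(s)$. Every scale $s'\in[r,3r)$ has
$\mu(s')\le\alpha(r)\le\Lambda\mu(r)$. So at most $\log_2\Lambda$
scales follow $r$.
\end{IEEEproof}

\subsection{Directed graphs and total cost}
In a directed graph we need only one universe. We compute $\ADS_T(v)$
with parameter $k+1$. After deleting $v$, it contains the bottom-$k$
sketch of $T\setminus\{v\}$, to which we apply HIP. Each predecessor
$w$ of $u$ has $0<d_{vw}\le d_{vu}$, and therefore
$\alpha(d_{vu})\le\Lambda_\infty\alpha(d_{vw})$. By
Lemma~\ref{hip:lem}, the variance is at most
$\Lambda_\infty C_\alpha(v)^2/(k-1)$.

\begin{theorem}\label{upper:thm}
Let $\alpha$ be a step kernel. Let $\Lambda=\Lambda_3(\alpha)$ if the
graph is undirected and $\Lambda=\Lambda_\infty(\alpha)$ if it is
directed. When $\Lambda<\infty$, sketches with parameter $k$ give
unbiased estimates of all the values $C_\alpha(v)$ with CV at most
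$2\sqrt{\Lambda/(k-1)}$. With
\[
B=\min\{n,\Lambda/\epsilon^2\}\ ,
\]
we can $\epsilon$-estimate $C_\alpha$ in $\tO(mB)$ expected time, or
in $2D$ passes with $\tO(nB)$ words of memory.
\end{theorem}
\begin{IEEEproof}
In the undirected case, the bound on the CV is \eqref{adapt:eq} with
the scales of Lemma~\ref{scales:lem}. The directed case was treated
above. If $\Lambda/\epsilon^2\ge n$, we store the graph and compute
all distances. Otherwise we take
$k=\lceil12\Lambda/\epsilon^2\rceil+1$ and apply Chebyshev's
inequality and Lemma~\ref{comp:lem}.
\end{IEEEproof}

\section{Lower bound on memory}\label{mem:sec}
Our lower bounds use very little about the kernel. A
\emph{$\lambda$-witness} is a pair of distances $x<y$ with
$\alpha(y)>0$ and $\alpha(y)\ge\lambda\alpha(x)$. If
$1<\lambda<\Lambda_\kappa(\alpha)$, there is a $\lambda$-witness with
$y\le\kappa x$. For step kernels this is also true for
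$\lambda=\Lambda_\kappa(\alpha)\in(1,\infty)$.

We consider randomized algorithms that read the edges in $p$ passes
and compute the estimates from their final memory contents. Random
bits are free, and an edge may appear twice in the stream.

\begin{theorem}\label{mem:thm}
There is a constant $\epsilon_0>0$ such that the following holds for
all $\epsilon\le\epsilon_0$ and all sufficiently large $n$. Let
$\alpha$ have a $\lambda$-witness $x<y$ with $\lambda\ge2$. Every
$p$-pass algorithm that $\epsilon$-estimates $C_\alpha$ on directed
graphs with $n$ nodes and hop diameter at most $2$ uses
\[
\Omega\big(n\min\{n,\lambda/\epsilon^2\}/p\big)
\]
bits. If $y\le3x$, the same holds for undirected graphs. The constants
do not depend on $\alpha$.
\end{theorem}

\subsection{Counting rare intersections}
The proof uses a communication problem that combines set disjointness
with Gap Hamming Distance. Compositions of this kind go back to
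Woodruff and Zhang \cite{WZ12}; see also \cite{PSW14} for one-way
protocols and \cite{SY26} for recent gap-majority lemmas. We give a
direct proof of the version we need, from two published results.
Information is measured in bits.

The first result is due to Braverman, Garg, Pankratov, and Weinstein
\cite{BGPW16}. In Gap Hamming Distance, two players hold strings in
$\{0,1\}^\ell$ and must decide whether their Hamming distance is at
least $\ell/2+\sqrt\ell$ or at most $\ell/2-\sqrt\ell$. There are
constants $\delta_0,c_0>0$ such that for large $\ell$, every protocol
with error at most $\delta_0$ has the following property. On uniform
inputs, and given the public coins, the transcript has mutual
information at least $c_0\ell$ with the inputs.

The second is due to Bar-Yossef, Jayram, Kumar, and Sivakumar
\cite{BJKS04}. Let $H(P,P')=\|\sqrt P-\sqrt{P'}\|_2$. Consider a
private-coin protocol in which each player holds one bit, and let
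$P_{ab}$ be the law of the transcript on inputs $a,b$. Then
\begin{equation}\label{cut:eq}
H(P_{00},P_{11})=H(P_{01},P_{10})\ .
\end{equation}
Moreover, if a uniform bit selects one of two laws $P,P'$, then a
sample from the selected law has mutual information at least
$H(P,P')^2/2$ with the bit.

\begin{lemma}\label{gap:lem}
Let $q\ge1$, $t\ge2$, and $L\ge L_0$ be integers, where $L_0$ is a
large constant. Alice and Bob hold matrices
$X,Y\in\{0,1\}^{q\times tL}$. Let $Z_a=\sum_bX_{ab}Y_{ab}$. Suppose
that for every row $a$ and every input with $Z_a\le2L$, the transcript
and the public coins determine $Z_a$ within $\sqrt L/6$, with
probability at least $2/3$. Then the protocol uses $\Omega(qtL)$ bits.
\end{lemma}
\begin{IEEEproof}
A constant number of repetitions reduces the error for each row to
$\delta_0$. Let $\Pi$ be the transcript and $|\Pi|$ its maximum
length. All information quantities below are conditioned on the public
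coins.

Give each cell $i$ of the matrix an independent type $\Theta_i$. The
type is $\mathsf S$ with probability $1/t$, and otherwise $\mathsf A$
or $\mathsf B$ with equal probability. The pair $W_i=(X_i,Y_i)$
consists of two independent uniform bits for type $\mathsf S$. It is
(uniform, $0$) for type $\mathsf A$, and ($0$, uniform) for type
$\mathsf B$. Given $\Theta$, all the input bits are independent. Let
$W_{\mathsf S}$ denote the inputs in the cells of type $\mathsf S$. We
bound $I(\Pi;W_{\mathsf S}\mid\Theta)$ from both sides.

\emph{From below.} Fix $\Theta$, and consider a row $a$ whose number
$\ell$ of cells of type $\mathsf S$ lies in $[L/2,2L]$. We solve Gap
Hamming Distance on $\ell$ bits. The players put their strings in
these cells, sample all other cells privately according to $\Theta$,
run the protocol, and exchange the Hamming weights of their strings.
The inner product of the strings is $Z_a\le2L$. The players therefore
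learn the Hamming distance within $\sqrt L/3<\sqrt\ell$, which
suffices. It follows that $\Pi$ has information at least
$c_0\ell-2\log_2(\ell+1)\ge c_0L/4$ about these $\ell$ cells.

By Chebyshev's inequality, each row has $\ell\in[L/2,2L]$ with
probability at least $1/2$. The rows are independent given $\Theta$,
so
\begin{equation}\label{below:eq}
I(\Pi;W_{\mathsf S}\mid\Theta)\ge c_0qL/8\ .
\end{equation}

\emph{From above.} Order the cells, and for each type $\theta$ let
\[
I_i^\theta=I(\Pi;W_i\mid\Theta_{-i},W_{<i},\Theta_i=\theta)\ .
\]
The chain rule gives
$\sum_{i,\theta}\Pr[\Theta_i=\theta]I_i^\theta=I(\Pi;W\mid\Theta)\le|\Pi|$.
Types $\mathsf A$ and $\mathsf B$ have probability at least $1/4$
each, so
\begin{equation}\label{AB:eq}
\sum_i(I_i^{\mathsf A}+I_i^{\mathsf B})\le4|\Pi|\ .
\end{equation}
Now apply the chain rule to the cells of type $\mathsf S$ only. Given
$\Theta$, the pair $W_i$ is independent of $W_{<i}$, so conditioning
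on all of $W_{<i}$ can only increase the term of cell $i$. Hence
\begin{equation}\label{S:eq}
I(\Pi;W_{\mathsf S}\mid\Theta)\le\frac1t\sum_iI_i^{\mathsf S}\ .
\end{equation}

We claim that $I_i^{\mathsf S}\le208(I_i^{\mathsf A}+I_i^{\mathsf B})$.
The variables $\Theta_{-i}$, $W_{<i}$, and the public coins are
independent of $\Theta_i$, so it suffices to prove the claim when they
are fixed. The later cells can then be sampled privately, and we have
a private-coin protocol on the bits $X_i,Y_i$, with laws $P_{ab}$. Put
$h_1=H(P_{00},P_{10})$ and $h_2=H(P_{00},P_{01})$. Then
$h_1^2\le2I_i^{\mathsf A}$ and $h_2^2\le2I_i^{\mathsf B}$.

By \eqref{cut:eq} and the triangle inequality, each $P_{ab}$ is within
$h_1+h_2$ of $P_{00}$. So any two of the four laws have
$H^2\le8(h_1^2+h_2^2)$. By convexity of $H^2$, the same bound holds
between $P_{ab}$ and their average $\bar P$. Since
$P_{ab}\le4\bar P$, we have
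\[
\mathrm{KL}(P_{ab}\|\bar P)\le\log_2e\sum\frac{(P_{ab}-\bar P)^2}{\bar P}
\le13\,H(P_{ab},\bar P)^2\ .
\]
The average of the left side over $a,b$ is $I_i^{\mathsf S}$, and the
claim follows. Together with \eqref{below:eq}--\eqref{S:eq} it gives
$c_0qL/8\le832|\Pi|/t$.
\end{IEEEproof}

\subsection{The reduction}
\begin{IEEEproof}[Proof of Theorem~\ref{mem:thm}]
Let
\begin{align*}
L&=\min\{\lfloor(36\epsilon)^{-2}\rfloor,\lfloor n/8\rfloor\}\ ,\\
t&=\min\{\lfloor\lambda\rfloor,\lfloor n/(4L)\rfloor\}\ ,
\end{align*}
and $q=n-tL-1$. Then $L\ge L_0$, $t\ge2$, $q\ge n/2$, and
$tL=\Omega(\min\{n,\lambda/\epsilon^2\})$.

The graph has a source for each row, a target for each column, and a
hub. There are edges of length $y/2$ from every source to the hub and
from the hub to every target. Alice inserts an edge $(a,b)$ of length
$x$ when $X_{ab}=0$, and Bob inserts it when $Y_{ab}=0$. The set $T$
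consists of the targets.

A path through the hub has length at least $y$. Any other path from a
source to a target is a single edge or, in the undirected case, has at
least three edges and length at least $3x\ge y$. So $d_{ab}=y$ if
$X_{ab}=Y_{ab}=1$, and $d_{ab}=x$ otherwise. The hop diameter is at
most $2$, and
\[
C_\alpha(a)=tL\,\alpha(x)+Z_a\big(\alpha(y)-\alpha(x)\big)\ .
\]
If $Z_a\le2L$, this is at most $3L\alpha(y)$, because $t\le\lambda$.
Also $\alpha(y)-\alpha(x)\ge\alpha(y)/2$. A $(1\pm\epsilon)$ estimate
thus determines $Z_a$ within $6\epsilon L\le\sqrt L/6$. The players
simulate the algorithm by sending its memory contents $2p$ times, and
Lemma~\ref{gap:lem} applies.
\end{IEEEproof}

\section{Lower bounds on running time}\label{time:sec}
We use two hypotheses, both for randomized algorithms.

\emph{Orthogonal Vectors (OV).} We are given sets $A$ and $B$ of
Boolean vectors of dimension $\lceil\log^2N\rceil$, with $|A|=N$ and
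$|B|=\lfloor N^\gamma\rfloor$. For all $\gamma\in(0,1]$ and
$\delta>0$, no algorithm decides in time $O(N^{1+\gamma-\delta})$
whether some $a\in A$ and $b\in B$ are orthogonal. This follows from
SETH \cite{Williams05}.

\emph{$k$-Cycle} \cite{LVW18,AHRVW19}. For every $\delta>0$ there is a
length $h$ such that no algorithm detects a cycle of length $h$ in
directed graphs with $m$ edges in time $O(m^{2-\delta})$.

We consider a sequence of kernels, where $\alpha_m$ is applied to
graphs with at most $m$ edges. We assume that the witnesses below can
be computed in $O(m)$ time and that the kernels can be evaluated
efficiently.

\begin{theorem}\label{time:thm}
Let $0<\delta\le\gamma\le1$, and suppose that $\alpha_m$ has an
$m^\gamma$-witness $x<y$ for all large $m$. Then no algorithm
$\frac13$-estimates $C_{\alpha_m}$ in time $O(m^{1+\gamma-\delta})$
\begin{enumerate}
\item on directed graphs, assuming OV;
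\item on undirected graphs, if $y\le2x$, assuming OV;
\item on undirected graphs, if $y\le3x$ and $\gamma\le1/2$, assuming
$k$-Cycle.
\end{enumerate}
\end{theorem}

In the proofs we write $\alpha$ for $\alpha_m$. We also take medians,
so that all estimates are correct with high probability. They then
distinguish any two values whose ratio exceeds $2$.

\subsection{Reduction from Orthogonal Vectors}
\begin{IEEEproof}[Proof of parts 1 and 2]
We use the gadget of \cite{RV13,AVW16}. There is a node for each
vector, a node for each coordinate, and a hub. We add edges $(a,i)$
when $a_i=1$ and $(i,b)$ when $b_i=1$, all of length $x/2$. Edges of
length $y/2$ lead from $A$ to the hub and from the hub to $B$. Let
$T=B$, and let $m=\Theta(N\log^2N)$ bound the number of edges.

A pair that is not orthogonal has distance $x$. An orthogonal pair has
distance $y$. Indeed, a path between them that avoids the hub exists
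only in the undirected case, and has length at least $2x\ge y$. So
$C_\alpha(a)\ge\alpha(y)$ if $a$ is in an orthogonal pair. Otherwise
$C_\alpha(a)=|B|\alpha(x)\le\alpha(y)/3$ for large $N$. The estimates
decide the instance in time $\tO(N^{1+\gamma-\delta})$.
\end{IEEEproof}

These two parts also hold with $T=V$, provided that
$\sup\alpha\le m^{1-\gamma-\Omega(1)}\alpha(y)$. Replace each node of
$B$ by $\lceil N/|B|\rceil$ copies. In the undirected case, also add a
second hub, joined to $A$ by edges of length $x/2$, so that the nodes
of $A$ are at distance $x$ from each other. An orthogonal pair now
contributes at least $N^{1-\gamma}\alpha(y)$. Without one, the sum is
at most $3N\alpha(x)+O(\log^2N)\sup\alpha$, which is of lower order.

Any $x\le y\le3x$ are connected by two steps of ratio at most $2$, so
$\Lambda_3\le\Lambda_2^2$. Parts 1 and 2 and Theorem~\ref{upper:thm}
therefore give the zero-one law.

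\begin{corollary}\label{law:cor}
Let $\alpha_m$ be step kernels, with $\Lambda$ as in
Theorem~\ref{upper:thm}. If $\Lambda=m^{o(1)}$, then $C_{\alpha_m}$
can be $\epsilon$-estimated in time $m^{1+o(1)}/\epsilon^2$. If
$\Lambda\ge m^\gamma$ for some $\gamma>0$ and all large $m$, then
under SETH it cannot be $\frac13$-estimated in time $m^{1+o(1)}$.
\end{corollary}

\subsection{Reduction from cycle detection}
The gadget above cannot separate near and far targets by a factor
larger than $2$. To reach $3$, we list the near pairs explicitly and
leave each source with one far target. The hard instance is encoded in
a small variation of the distance to that target.

\begin{IEEEproof}[Proof of part 3]
Let $h$ be the length given by the hypothesis for $\delta/2$. Consider
a directed graph with $m_0$ edges, and put $m=2m_0$. Color the nodes
at random with $\mathbb Z_h$ \cite{AYZ95}, and keep the edges that
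increase the color by one. Split each node $i$ of color $0$ into a
node $i$ with its outgoing edges and a node $i'$ with its incoming
edges. We obtain layers $V_0,\ldots,V_h$. A path from $i\in V_0$ to
$i'\in V_h$ is an $h$-cycle, and a given $h$-cycle yields such a path
with probability at least $h^{-h}$. So it suffices to decide whether
some $i$ reaches $i'$.

\emph{Choosing the distances.} Let $J=2(h+2)$, and let
$x=x_0<x_1<\cdots<x_J=y$ be equally spaced. Let $j\ge1$ be the largest
index with $\alpha(x_j)>5\alpha(x_{j-1})$. It exists once
$m^\gamma>5^J$. Put $y^-=x_{j-1}$, $y^+=x_j$, and
$t=\lfloor m^\gamma/5^J\rfloor$. The kernel grows by a factor of at
most $5$ in each later step, so $\alpha(y)\le5^{J-1}\alpha(y^+)$.
Therefore
\begin{equation}\label{gapk:eq}
\alpha(y^-)\le\alpha(y^+)/5\ ,\qquad t\,\alpha(x)\le\alpha(y^+)/5\ .
\end{equation}
Let $\eta=x/J$ and $\omega=(y^--h\eta)/2$. Since $y\le3x$, we have
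$y^+-y^-\le2\eta$, and hence
\begin{equation}\label{omega:eq}
2\omega\ge y^+-(h+2)\eta=y^+-x/2\ge x/2\ .
\end{equation}

\emph{The graph.} Partition $V_0$ into $O(m^{1-\gamma})$ batches of
size at most $t$. For a batch $I$, take the layered graph with
undirected edges of length $\eta$. For each $i\in I$, add two
\emph{terminals} $a_i$ and $b_i$, joined to $i$ and to $i'$
respectively by edges of length $\omega$. Add an edge $a_ib_{j}$ of
length $x$ for all $i\ne j$ in $I$. Join all terminals to a hub by
edges of length $y^+/2$. Let $T=\{b_i\mid i\in I\}$. The graph has at
most $m_0+t^2+4t\le m$ edges, since $\gamma\le1/2$.

\emph{Distances.} Consider a simple path from $a_i$ to some $b_j$. If
it visits the hub, its length is at least $y^+$. Otherwise, cut it at
the terminals. Each piece is either an edge of length $x$ or a passage
through the layers, of length at least $2\omega$. Suppose that there
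are at least two pieces. If all are edges, there are at least three,
and the length is at least $3x\ge y^+$. If one is a passage, the
length is at least $(y^+-x/2)+x/2=y^+$ by \eqref{omega:eq}.

A single passage has length $2\omega+h\eta=y^-$ if it moves forward in
every step. Otherwise it uses at least $h+2$ layer edges and has
length at least $y^-+2\eta\ge y^+$. We conclude that $d_{a_ib_j}=x$
for $j\ne i$. Moreover, $d_{a_ib_i}=y^-$ if $i$ reaches $i'$, and
$d_{a_ib_i}=y^+$ otherwise.

By \eqref{gapk:eq}, $C_\alpha(a_i)\le\frac25\alpha(y^+)$ in the first
case, and $C_\alpha(a_i)\ge\alpha(y^+)$ in the second. The estimates
thus settle the whole batch. The total time is
$\tO(m^{1-\gamma}\cdot m^{1+\gamma-\delta})=\tO(m^{2-\delta})$, which
contradicts the hypothesis.
\end{IEEEproof}

\section{Extension: Node-dependent kernels}\label{ext:sec}
We now treat the statistics \eqref{Q:eq}. Each $g(u,\cdot)$ is a step
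kernel, the tables have total size $\tO(m)$, and the nonzero values
lie in $[1,n^{O(1)}]$. This includes the weighted centralities
$\sum_u\beta(u)\alpha(d_{vu})$ of \cite{HIP}.

\begin{theorem}\label{ext:thm}
Let $0<\delta\le1$. Let $\Lambda$ be the maximum over $u$ of
$\Lambda_{3+\delta}(g(u,\cdot))$ if the graph is undirected, and of
$\Lambda_\infty(g(u,\cdot))$ if it is directed. In $\tO(km/\delta)$
expected time we can compute unbiased estimates of all the values
$Q_g(v)$ with CV at most $2\sqrt{\Lambda/(k-1)}$.
\end{theorem}
\begin{IEEEproof}
Consider an undirected graph, and use geometric scales with ratio
$1+\delta/3$. A pair $(v,u)$ has \emph{class} $(s,j)$ if $s(d_{vu})=s$
and $2^j\le g(u,d_{vu})<2^{j+1}$. There are $O(\delta^{-1}\log^2n)$
classes. We estimate the contribution of each class with its own
independent ranks.

Fix $(s,j)$. Let $T'$ be the set of nodes $w$ such that
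$g(w,y)\in[2^j,2^{j+1})$ for some $y\in[s,(1+\delta/3)s)$, and let
$\rho_w>s$ be the supremum of these $y$. Build the annular sketch for
the targets $T'$ and the single scale $s$, with one change. In each
bottom-$k$ ADS, order the nodes by $d_{vw}-\rho_w$. The pivots still
use ordinary distances, so Lemmas~\ref{sep:lem} and~\ref{fail:lem}
continue to hold. Let
\[
F(v)=\{w\in T'\mid s/3\le d_{vw}<\rho_w\}\ .
\]
Each $w\in F(v)$ has $g(w,y)\ge2^j$ for some
$y\in[d_{vw},(3+\delta)d_{vw}]$. Therefore
$g(w,d_{vw})\ge2^j/\Lambda$, and $|F(v)|\le\Lambda Q_g(v)/2^j$.

If $(v,u)$ has class $(s,j)$, then $d_{vu}<\rho_u$, because the steps
of the kernel are open on the right. Every predecessor $w$ of $u$ then
has $d_{vw}<\rho_w$, so it lies in $F(v)$ or in the core. The ring is
contained in $F(v)$. As in Theorem~\ref{var:thm}, the expected number
of predecessors is at most $2|F(v)|$. The pair thus adds at most
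\[
\frac{2\Lambda Q_g(v)\,g(u,d_{vu})^2}{2^j(k-1)}
\le\frac{4\Lambda Q_g(v)\,g(u,d_{vu})}{k-1}
\]
to the variance. Summing over $u$ proves the bound.

In a directed graph, the class is $j$ alone. We let $y$ range over all
positive values below a number that exceeds every finite distance, and
define $T'$ and $\rho_w$ accordingly. We use one ADS of $T'$, in the
same order and with $v$ deleted as in Section~\ref{est:sec}. Every
predecessor $w$ now has $g(w,d_{vw})\ge2^j/\Lambda$, and the same
calculation applies.
\end{IEEEproof}

\subsection*{Conclusion}
The cost of estimating a distance-based statistic for all nodes is
determined by how fast its kernel can grow. In directed graphs, the
ADS and HIP are already optimal. In undirected graphs, annular
sketches handle all kernels of polynomial growth in near-linear time,
and their dependence on the growth over a factor of $3$ is optimal.

Our memory bounds are unconditional and, for $\Lambda\ge2$ and
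constant hop diameter, tight up to logarithmic factors. The time
bounds are conditional and leave three questions open. We have not
shown that the factor $1/\epsilon^2$ is necessary for time. We have
not determined the exponent for undirected graphs when $\Lambda_3$
exceeds $\sqrt m$. Finally, the tight bounds in terms of $\Lambda_3$
use a target set $T\ne V$; for $T=V$ we have only the bound in terms
of $\Lambda_2$, under the condition stated in Section~\ref{time:sec}.

\end{document}
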